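\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\E}{\mathbb E}
\newcommand{\cP}{\mathcal P}
\newcommand{\cL}{\mathcal L}
\newcommand{\cK}{\mathcal K}
\newcommand{\cE}{\mathcal E}

\title{Thin Sets of Primes Are Not Sumsets\\ of Two Large Sets}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\section{Introduction.}

We begin with notation. For a set $J$ of integers, $|J|$ is its cardinality
(possibly infinite), $J(x)$ counts its elements in $[1,x]$, and $J_p$ is the
set of residue classes modulo the prime $p$ that it meets. We write
$A+B=\{a+b:a\in A,\ b\in B\}$, $e(t)=e^{2\pi it}$ and $\T=\mathbb R/\Z$. The
measure of $\Omega\subseteq\T$ is $|\Omega|$, and $\omega(m)$ is the number of
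prime divisors of $m$. The symbols $\ll$ and $\gg$ are Vinogradov's.

Ostmann \cite{Ostmann} conjectured that no sumset $A+B$ with $|A|,|B|\geq2$
agrees with the primes from some point on. Elsholtz \cite{Elsholtz} settled
the analogue with three summands, and showed that in a counterexample $A(x)$
and $B(x)$ would lie within powers of $\log x$ of $\sqrt x$. These bounds were
sharpened by Elsholtz and Harper \cite{EH} and by Leonetti \cite{Leonetti}.
Green and Harper \cite{GH} reduced the conjecture to an inverse problem for
the large sieve; see \cite{CMPY} for recent progress on that problem. A proof
of Ostmann's conjecture has now been announced by OpenAI \cite{OpenAI}. That
statement concerns sumsets which contain every large prime.

Croot and Elsholtz \cite{CE} considered sumsets which contain only a thin
set of primes. They conjectured that if $A,B,C$ have at least two elements
each, $A+B+C$ consists of primes, and $(A+B+C)(x)\gg x/\log^\kappa x$, then
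\begin{equation}\label{pairs}
\min(|A+B|,\ |A+C|,\ |B+C|)\ \leq\ \kappa.
\end{equation}
Their Main Theorem proves this for \emph{regular} triples. Regularity means
that for each $\epsilon>0$ there is a $D$ such that, for large $x$, the sums
up to $x$ with more than $\log^Dx$ representations account for fewer than
$\epsilon A(x)B(x)C(x)$ representations.

We remove the regularity hypothesis, and we show that two summands suffice.

\begin{theorem}{\bf (Main Theorem)}\label{main}
Let $A,B$ be sets of positive integers such that all but finitely many
elements of $A+B$ are prime. If $K\geq1$ is an integer and $|A|,|B|\geq K$,
then
$$
(A+B)(x)\ \leq\ A(x)B(x)\ \ll_{A,B,K}\ \frac{x}{\log^Kx}.
$$
\end{theorem}

\begin{corollary}\label{cor}
Let $h\geq2$ and $\kappa>0$, and let $A_1,\dots,A_h$ be sets of positive
integers such that all but finitely many elements of $A_1+\cdots+A_h$ are
prime. If
$$
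\limsup_{x\to\infty}\ \frac{(A_1+\cdots+A_h)(x)}{x/\log^\kappa x}\ >\ 0,
$$
then the sumset of some $h-1$ of the sets has at most $\kappa$ elements.
\end{corollary}

The case $h=3$ contains the Croot--Elsholtz conjecture (\ref{pairs}). The
case $h=2$, $\kappa=1$ contains Ostmann's conjecture, and shows also that no
set of primes of positive relative upper density is a sumset $A+B$ with
$|A|,|B|\geq2$.

\bigskip
\noindent{\bf Note:} On the Hardy--Littlewood conjecture, the exponent $K$ is
best possible for every $K$. Take for $A$ an admissible $K$-tuple, and for $B$
the set of all $n$ such that $n+A$ consists of primes. Then
$(A+B)(x)\gg x/\log^Kx$.
\bigskip

The Main Theorem rests on a statement about a single value of $x$. If
$A,B\subseteq[1,x]$ and $A+B$ consists of primes, the large sieve gives
$\min(|A|,|B|)\ll\sqrt x$; compare \cite{PSS}. Shao \cite{Shao} passed the
corresponding barrier $x^{1/3}$ for three summands. We pass it for two.

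\begin{theorem}\label{finite}
There is an absolute constant $c>0$ such that the following holds for all
large $x$. If $A,B\subseteq\{1,\dots,x\}$ and $A+B$ consists of primes, then
$$
\min(|A|,|B|)\ \leq\ \sqrt x\,\exp(-(\log x)^c).
$$
\end{theorem}

The bound is expected to be $x^{o(1)}$. We do not obtain a power saving, and
our constant $c$ is very small.

Here is the plan of the proof. At a prime $n>q$ the Ramanujan sum $c_q(n)$
equals $\mu(q)$. Hence the exponential sums of $A$ and $-B$, restricted to
Farey fractions $a/q$ with $q$ a little below $\sqrt x$, correlate strongly
once they are weighted by a suitable Gowers uniform function $\gamma(q)$. On
the other hand, each set misses many classes modulo many small primes. This
puts its restricted exponential sum near the range of a high power $L^r$ of an
operator that moves between Farey fractions by steps with smooth denominators.
Averaging over the ways to distribute the small primes among the $r$ steps, we
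write $L^r$ as a mean of operators with very small entries. Between two such
operators, $\gamma$ acts like a random sign, and the correlation disappears.
This last step fails on a small set of frequencies, which we control by an
uncertainty principle.

The one deep input is Leng's bound for the Gowers norms of the von Mangoldt
function \cite{Leng}, which builds on \cite{LSS} and \cite{TT}. The combined
use of the large and larger sieves follows \cite{Elsholtz} and \cite{CE}. The
use of additive structure to strengthen the larger sieve is due to Green and
Harper \cite{GH}, and appears also in \cite{Shao}. Our uncertainty principle
is in the spirit of restriction estimates for sieves \cite{GTr}. We believe
that a gain from permuting auxiliary primes also occurs in \cite{OpenAI}, and
we claim no priority for that idea. No result of that preprint is used.

\section{Proof of the Main Theorem (Theorem \ref{main}).}

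We assume Theorem \ref{finite} here. The lemmas we quote are in Section
\ref{technical}. We first show that if $A,B\subseteq\{1,\dots,x\}$,
$1\leq|A|\leq|B|$, and $A+B$ consists of primes, then
\begin{equation}\label{product}
|A||B|\ \ll\ x\log^4x\left(\frac1{|A|}+\exp(-(\log x)^c)\right).
\end{equation}
Put $y=\min(|A|,x^{1/4})$. We claim that $|B|\ll xy^{-2}\log^4x$. This is
trivial unless $y/\log^2x$ is large. In that case Lemma \ref{gallagher}(a) and
Cauchy's inequality give
$$
\sum_{y/2<p\leq y}\frac{|A_p|}{p}\ \gg\ \frac{y}{\log^2x},
$$
and each term is at most $1$. The set $B\cap(\sqrt x,x]$ avoids the classes
$-A_p$ for $p\leq y$. The claim follows from Lemma \ref{large}(b), on keeping
only the moduli that are products of two primes from $(y/2,y]$. It gives
(\ref{product}) at once if $|A|\leq x^{1/4}$, and by Theorem \ref{finite}
otherwise.

Now let $A,B$ be as in the Main Theorem. If one of them is finite, we apply
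Lemma \ref{brun} to $K$ of its elements and are done. If both are infinite, we
delete finitely many elements so that every sum is prime. Lemma \ref{brun}
gives $A(x),B(x)\ll x/\log^{2K+4}x$. This suffices when
$\min(A(x),B(x))\leq\log^{K+4}x$, and (\ref{product}) covers the remaining
case. The Main Theorem follows.

For Corollary \ref{cor}, note that some $A_i$ is infinite. If the sumset of
the other sets had at least $K=\lfloor\kappa\rfloor+1$ elements, the Main
Theorem would contradict the hypothesis.

\section{Proof of Theorem \ref{finite}.}\label{proof2}

Let $x$ be a large integer. In terms of an even integer $k$, put
\begin{gather*}
r=k^{10^7},\qquad P=r^4,\qquad W=k^k,\qquad U=W^{2500},\qquad Y=P^k=W^{4\cdot10^7},\\
T=Y^{r/1000}=U^{16r},\qquad Q=\sqrt x/Y,\qquad \delta=1/(8x),\qquad j=10^7.
\end{gather*}
Our first proposition chooses $k$ and the weight $\gamma$. The norms
$U^s[N]$ are the normalized Gowers norms on $\{1,\dots,N\}$, as in \cite{TT}.

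\begin{proposition}\label{weight}
Let $N=\lfloor\sqrt x\rfloor$. For an absolute constant $c_0>0$, there are an
even integer $k\geq(\log x)^{c_0}$ with $P^2\leq(\log x)^{1/20}$ and a
function $\gamma:\{1,\dots,N\}\to[-1,1]$ such that $\gamma(q)=0$ whenever $q$
has a prime factor at most $e^{P^2}$, and
$$
\|\gamma\|_{U^{2j}[N]}\leq e^{-P^2},\qquad
\Bigl|\sum_{Q/2<q\leq Q}\gamma(q)\mu(q)\Bigr|\geq Qe^{-2k}.
$$
\end{proposition}

We will often use that $\log x\leq k^{O(1)}=W^{o(1)}$, that any fixed power of
$T$ is at most $e^{r^2}$, and that $e^{P^2}=x^{o(1)}$. It suffices to reach a
contradiction from $|A|,|B|\geq2\sqrt x e^{-k}$.

The two sets cannot both have $x^{2/5}$ elements below $\sqrt x$. If they
did, their parts in $(x^{1/3},\sqrt x]$ would together occupy at most $p$
classes modulo each $p\leq x^{1/3}$, and Lemma \ref{gallagher}(a) would give
$\frac43\log x\leq\log x+O(1)$. So we may delete the elements up to $\sqrt x$
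from one of the sets. Put $A_1=A$ and $A_2=-B$. Then $|A_i|\geq\sqrt xe^{-k}$,
every element of $A_1-A_2$ is a prime in $(\sqrt x,2x]$, and $(A_1)_p$ and
$(A_2)_p$ are disjoint for $p\leq\sqrt x$. By Lemma \ref{gallagher}(a),
$$
\sum_{p\leq\sqrt xe^{-k}}\log p\left(\frac1{|(A_1)_p|}+\frac1{|(A_2)_p|}-\frac4p\right)
\ \leq\ 4k+O(1),
$$
and every term is nonnegative. Call $p$ \emph{balanced} if both sets occupy at
least $p/k^2$ classes. For $y=P$ and $y=U$, the interval $(y/2,y]$ contains
only $O(y/(k\log y))$ unbalanced primes, and hence at least $y/(3\log y)$
balanced ones. Let $\cP$ be the set of balanced primes in $(P/2,P]$.

Let $S\subset\T$ be the union of the disjoint arcs $a/q+[-\delta,\delta)$,
where $(a,q)=1$, $Q/2<q\leq Q$, and $q$ has no prime factor in $\cP$. There are
at most $x$ arcs, and $|S|\leq Y^{-2}$. Let $\Gamma$ equal $\gamma(q)$ on the
arc around $a/q$, and $0$ outside $S$.

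We work with operators on $L^2(\T)$. Functions on $\T$, such as $1_S$ and
$\Gamma$, act by multiplication, and $(\sigma_sh)(\theta)=h(\theta+s)$. A
periodic function $F(n)=\sum_\alpha\hat F(\alpha)e(n\alpha)$ on $\Z$ acts as
$\sum_\alpha\hat F(\alpha)\sigma_\alpha$; we call the $\alpha$ with
$\hat F(\alpha)\neq0$ its \emph{frequencies}. Thus $F$ sends
$\sum\phi(n)e(n\theta)$ to $\sum F(n)\phi(n)e(n\theta)$, and it is
self-adjoint if it is real. If $\cK=\sum_sc_s(\theta)\sigma_s$ is a finite
sum, we call $\cK(\theta,\theta+s)=c_s(\theta)$ its \emph{entries}. These
multiply like matrix entries. Row and column sums always refer to absolute
values, and by Schur's test a common bound for them is a bound for $\|\cK\|$.

In the next three propositions $i\in\{1,2\}$ is fixed, and the objects
constructed depend on it.

\begin{proposition}\label{uncertainty}
There are a set $A_i'\subseteq A_i$ with $|A_i'|\geq|A_i|/\log x$, a set $\cL$
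of primes in $(U/2,U]$, and real functions $g_\ell$ of period $\ell\in\cL$ with
$|\hat g_\ell|\leq1$, whose average $G$ has the following properties. First,
$|G|\geq1/2$ on $A_i'$. Second, $\|1_\Omega G\|\leq W^{-24}$ whenever $\Omega$
is a union of at most $x^3$ arcs and $|\Omega|\leq U^{-2}$.
\end{proposition}

Define
$$
v_i(\theta)\ =\ \Bigl(\frac{Y}{|A_i'|}\Bigr)^{1/2}\,1_S(\theta)\sum_{n\in A_i'}e(n\theta).
$$
For $n\in A_1-A_2$ and $q\leq Q$ we have $\sum_{(a,q)=1}e(an/q)=\mu(q)$ and
$\int_{-\delta}^\delta e(n\beta)\,d\beta\geq\delta$. Therefore
\begin{equation}\label{lower}
|\langle\Gamma v_1,v_2\rangle|\ \geq\ Y(|A_1'||A_2'|)^{1/2}\,\delta\,Qe^{-2k}
\ \geq\ \frac{e^{-3k}}{8\log x}\ \geq\ \frac1W.
\end{equation}

We now prepare an upper bound for the same quantity. Let $m$ be the random
product in which each prime of $\cP$ appears independently with probability
$1/(P+1)$. Independently, let $d$ be the product of two independent uniform
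elements of $\cL$. Call $D\subseteq\T$ \emph{negligible} if it is a union of
at most $x^2$ arcs and $|D|\leq T^{-10^8}$.

\begin{proposition}\label{operator}
There is an operator $L_i=\E\,[1_SH_{m,d}1_S]$ with the following properties.

{\rm(a)} The frequencies of $H_{m,d}$ have the form $b/m+b'/d$ with
$(b,m)=1$, and $|\hat H_{m,d}|\leq U^6$. Also $H_{m,d}=0$ unless
$k<\omega(m)\leq2k$.

{\rm(b)} We have $\|v_i\|\leq W^2$, and there is a $u_i\in L^2(\T)$ with
$$
\|v_i-L_i^ru_i\|\leq3W^{-5},\qquad\|u_i\|\leq T^{1/4},
$$
such that $\|1_Du_i\|\leq T^{-7}$ for every negligible $D$.
\end{proposition}

Call an operator \emph{admissible} if its row and column sums are at most $T$
and it has the form
\begin{equation}\label{form}
\sum_{s_1,\dots,s_r\in M^{-1}\Z/\Z}c(s_1,\dots,s_r)\,
1_S\sigma_{s_1}1_S\cdots\sigma_{s_r}1_S,
\end{equation}
with a positive integer $M\leq T^{3000}$ and constants
$|c(s_1,\dots,s_r)|\leq T$. Call it \emph{flat} if, in addition, all its
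entries are at most $T^{-30}$ in absolute value.

\begin{proposition}\label{decomposition}
We have $L_i^r=\E\,\cK_i$, where $\cK_i$ is a random admissible operator
which is flat with probability at least $1-T^{-30}$.
\end{proposition}

\begin{proposition}\label{cancellation}
If $\cK_1$ and $\cK_2$ are flat, there is a negligible set $D$ such that
$\|\cK_2^*\Gamma\cK_1(1-1_D)\|\leq T^{-1}$.
\end{proposition}

Take $\cK_1$ and $\cK_2$ to be independent. We always have
$\|\cK_2^*\Gamma\cK_1\|\leq T^2$. When both are flat, we split $u_1$ into its
parts on and off $D$. This gives
\begin{align*}
|\langle\Gamma L_1^ru_1,L_2^ru_2\rangle|
&\leq\E\,|\langle\cK_2^*\Gamma\cK_1u_1,u_2\rangle|\\
&\leq2T^{-30}T^2T^{1/2}+T^2T^{-7}T^{1/4}+T^{-1}T^{1/2}\ \leq\ 2T^{-1/2}.
\end{align*}
By Proposition \ref{operator}(b), it follows that
$|\langle\Gamma v_1,v_2\rangle|\leq2T^{-1/2}+7W^{-3}$. This contradicts
(\ref{lower}), and Theorem \ref{finite} is proved.

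\section{Statements and Proofs of Some Technical Lemmas.}\label{technical}

The first two lemmas are classical; see \cite{HR} and \cite{Montgomery}.

\begin{lemma}{\bf (Brun's Sieve)}\label{brun}
For fixed distinct integers $a_1,\dots,a_K$, the number of positive $n\leq x$
for which every $n+a_i$ is prime is $O(x/\log^Kx)$.
\end{lemma}

\begin{lemma}{\bf (The Large Sieve)}\label{large}
{\rm(a)} If $\phi$ is supported on an interval of length $O(x)$, and $\alpha$
runs over distinct points of $\T$ that are fractions with denominator at most
$\sqrt x$, then
$\sum_\alpha|\sum_n\phi(n)e(n\alpha)|^2\ll x\sum_n|\phi(n)|^2$.

{\rm(b)} If $J\subseteq\{1,\dots,x\}$ avoids $\nu_p<p$ classes modulo each
prime $p$, then
$$
|J|\ \ll\ x\Big/\sum_{q\leq\sqrt x}\mu^2(q)\prod_{p\mid q}\frac{\nu_p}{p-\nu_p}.
$$
\end{lemma}

For a finite subset $J$ of an abelian group, let $\cE(J)$ be the number of
solutions of $n_1-n_2=n_3-n_4$ in $J$. Part (a) of the next lemma is
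Gallagher's larger sieve \cite{Gallagher}.

\begin{lemma}\label{gallagher}
Let $J$ be a set of integers in an interval of length $X\geq2$.

{\rm(a)} If $y\leq|J|$, then $\sum_{p\leq y}|J_p|^{-1}\log p\leq\log X+O(1)$.

{\rm(b)} If $y\leq\cE(J)/|J|^2$, then
$\sum_{p\leq y}\cE(J_p)^{-1/3}\log p\leq\log X+O(1)$.
\end{lemma}

\begin{lemma}\label{spacing}
Let $m>1$ be a product of distinct primes from $\cP$, let $(b,m)=(d,m)=1$, and
suppose that $md\leq Y^2$. Then no two points of $S$ differ by $b/m+b'/d$, for
any integer $b'$.
\end{lemma}

The next lemma is a form of the generalized von Neumann inequality; compare
\cite{GT}.

\begin{lemma}\label{neumann}
Let $s\geq2$, let $\gamma:\{1,\dots,N\}\to[-1,1]$, and let $I,I'$ be
arithmetic progressions in $[1,N]$ and $[0,N]$ respectively. For
$1\leq\nu<s$, let $t_\nu,t_\nu'$ be integers with $0<|t_\nu|\leq N$ and
$t_\nu y-t_\nu'q\in[1,N]$ for all $q\in I$, $y\in I'$. Then
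$$
\sum_{q\in I,\ y\in I'}\gamma(q)\prod_{\nu<s}\gamma(t_\nu y-t_\nu'q)
\ \ll_s\ N^2(\log N)\|\gamma\|_{U^s[N]}.
$$
Also $\sum_{q\in I}\gamma(q)\ll_sN(\log N)\|\gamma\|_{U^s[N]}$.
\end{lemma}

To state our last input, put $z=\exp((\log N)^{1/10})$. Let $\Lambda_0(n)$
equal $\prod_{p<z}p/(p-1)$ if $n$ has no prime factor below $z$, and $0$
otherwise. An \emph{exceptional zero} is a real zero $\beta>1-c'/\log z$ of
$L(s,\chi)$, where $\chi$ is a primitive real character of conductor $q_0<z$
and $c'$ is a small absolute constant. There is at most one, and it satisfies
$1-\beta\gg q_0^{-1/2}(\log q_0)^{-2}$; see \cite[Chapter 11]{MV}. Put
$\Lambda_1(n)=\Lambda_0(n)(1-n^{\beta-1}\chi(n))$ if it exists, and
$\Lambda_1=\Lambda_0$ if not. The first bound below is
\cite[Theorem 7]{Leng}, and the second is \cite[Theorem 2.5]{TT}.

\begin{lemma}{\bf (Leng; Tao and Ter\"av\"ainen)}\label{leng}
For each $s\geq2$ there is a $c_1>0$ such that
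$$
\|\Lambda-\Lambda_1\|_{U^s[N]}\ll_s\exp(-(\log N)^{c_1})
$$
and, if there is an exceptional zero,
$\|\Lambda_1-\Lambda_0\|_{U^s[N]}\ll_sq_0^{-c_1}$.
\end{lemma}

\noindent{\bf Proof of Lemma \ref{gallagher}.}
Let $w$ be a probability measure on the integers of an interval of length at
most $2X$, with $\max w\leq1/y$. Write $w_p(b)$ for the mass of the class $b$
modulo $p$. Since $\sum_{p\mid n}\log p\leq\log|n|$ for $n\neq0$, and
$\sum_{p\leq y}\log p\ll y$, we have
\begin{equation}\label{collisions}
\sum_{p\leq y}\log p\sum_bw_p(b)^2\ \leq\ \log X+O(1).
\end{equation}
Taking $w$ uniform on $J$ and using Cauchy's inequality gives (a).

For (b), take $w(n)=|J\cap(J+n)|^2/\cE(J)$, which is supported on $[-X,X]$.
Then (\ref{collisions}) holds, and for the same reasons
$\sum_{p\leq y}w_p(0)\log p\leq\log X+O(1)$. Now $\cE(J)w_p(0)$ counts
solutions of $n_1-n_2=n_3-n_4\equiv0\pmod p$. Fixing $n=n_1-n_3$, we are
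counting congruent pairs $n_1,n_2$ in $J\cap(J+n)$. This set occupies at most
$\rho(n)=|J_p\cap(J_p+n)|$ classes, and $\sum_b\rho(b)^2=\cE(J_p)$. Two uses of
Cauchy's inequality give
$$
w_p(0)\ \geq\ \sum_{\rho(b)>0}\frac{w_p(b)}{\rho(b)}
\ \geq\ \Bigl(\sum_bw_p(b)\rho(b)\Bigr)^{-1}
\ \geq\ \Bigl(\cE(J_p)\sum_bw_p(b)^2\Bigr)^{-1/2}.
$$
By the inequality of the means,
$2w_p(0)+\sum_bw_p(b)^2\geq3\cE(J_p)^{-1/3}$. Multiplying by $\log p$ and
summing proves (b).

\bigskip
\noindent{\bf Proof of Lemma \ref{spacing}.}
Suppose the two points lie in the arcs around $a/q$ and $a'/q'$. Then
$a/q-a'/q'-b/m-b'/d$ is within $2\delta$ of an integer. But $m$ is coprime to
$qq'd$, so this fraction has denominator divisible by $m$ and at most
$Q^2md\leq x$. Its distance from the integers is therefore at least
$1/x>2\delta$.

\bigskip
\noindent{\bf Proof of Lemma \ref{neumann}.}
Work in $\Z/p\Z$ for a prime $4N<p\leq8N$, extending $\gamma$ by zero. The
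first sum has the form $\sum_{q,y}(\gamma1_I)(q)\prod_{\nu=1}^sf_\nu(y+\lambda_\nu q)$
with $|f_\nu|\leq1$. After $s$ applications of Cauchy's inequality it is at
most $p^2\|\gamma1_I\|_{U^s(\Z/p\Z)}$. The second sum is at most
$p\|\gamma1_I\|_{U^s(\Z/p\Z)}$. The Fourier coefficients of $1_I$ have
absolute sum $O(\log p)$, and the $U^s$ norm is unchanged by multiplication
by a character. Finally, $\|\gamma\|_{U^s(\Z/p\Z)}\ll_s\|\gamma\|_{U^s[N]}$.

\section{Proof of Proposition \ref{weight}.}

Put $C=8\cdot10^7$, so that $P^2=k^C$. Apply Lemma \ref{leng} with $s=2j$,
taking $c_1\leq1/10$, and let $k_1=2\lceil(\log N)^{c_1/(3C)}\rceil$.

If there is no exceptional zero, or if $q_0\leq e^{k_1}$, take $k=k_1$ and
$\Lambda^\sharp=\Lambda_1$. Otherwise take $k=2\lceil k_1^{1/(3C)}\rceil$ and
$\Lambda^\sharp=\Lambda_0$. In both cases $k$ has the required size, and
$$
\|\Lambda-\Lambda^\sharp\|_{U^{2j}[N]}\ \ll\ \exp(-k^{2C}).
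$$
Moreover $0\leq\Lambda^\sharp\ll\log z$, and $\Lambda^\sharp(q)\gg e^{-k}$
for all $q\geq2$ with no prime factor below $z$.

Let $\Lambda'$ be the restriction of $\Lambda$ to the primes $p\geq z$, and put
$\gamma=(\Lambda'-\Lambda^\sharp)/\log x$. Replacing $\Lambda$ by $\Lambda'$
changes $O(\sqrt N)$ values, so it changes the Gowers norm by at most a
negative power of $N$. Since $z>e^{P^2}$, only the last assertion of the
Proposition remains to be checked.

We have $\gamma(q)(1+\mu(q))\leq0$ for every $q$, because the second factor
vanishes at primes. There are $\gg Q/\log x$ products of two distinct primes
exceeding $z$ in $(Q/2,Q]$, and at each of them
$-\gamma(q)(1+\mu(q))\gg e^{-k}/\log x$. By Lemma \ref{neumann}, the sum of
$\gamma$ over $(Q/2,Q]$ is $O(QYe^{-P^2}\log x)$. Hence
$$
-\sum_{Q/2<q\leq Q}\gamma(q)\mu(q)\ \gg\ \frac{Qe^{-k}}{\log^2x},
$$
which is more than we need.

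\section{Proof of Proposition \ref{uncertainty}.}\label{secunc}

Write $J=A_i$. For a balanced prime $p$, let $f_p(n)$ be $1$ if $n$ lies in a
class of $J_p$, and $-|J_p|/(p-|J_p|)$ otherwise. Then
\begin{equation}\label{fp}
f_p=1\ \text{on }J,\qquad\hat f_p(0)=0,\qquad
\sum_\alpha|\hat f_p(\alpha)|^2=\frac{|J_p|}{p-|J_p|}\leq k^2.
\end{equation}
Put $\tau=W^{-25}=U^{-1/100}$. For balanced $\ell\in(U/2,U]$, write
$f_\ell=g_\ell+g_\ell'$, where $g_\ell$ collects the Fourier coefficients of
absolute value at most $\tau$. Both parts are real.

Let $\nu=\lfloor\log x/(2\log U)\rfloor$, so that $x^{1/2-o(1)}\leq U^\nu\leq\sqrt x$.
Choose disjoint sets $\cL_1,\dots,\cL_\nu$ of balanced primes in $(U/2,U]$,
each with at least $U/(2\log x)$ elements. Let $G_t$ and $G_t'$ be the
averages of $g_\ell$ and $g_\ell'$ over $\cL_t$. Then $G_t+G_t'=1$ on $J$.

\bigskip
\noindent{\bf The first property.} We claim that for some $t$ we have
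$|G_t|\geq1/2$ on at least $|J|/\log x$ elements of $J$. If not, the product
$G'=G_1'\cdots G_\nu'$ satisfies $|G'|\geq2^{-\nu}$ on at least half of $J$.
By (\ref{fp}),
$$
\Bigl(\sum_\alpha|\hat G_t'(\alpha)|^{4/3}\Bigr)^3\ \leq\
\frac{k^6\tau^{-2}}{|\cL_t|}\ \leq\ U^{-0.98+o(1)},
$$
and so $(\sum_\alpha|\hat G'(\alpha)|^{4/3})^3\leq x^{-0.49+o(1)}$. The
frequencies of $G'$ have denominators at most $\sqrt x$. Put
$\Psi(\theta)=\sum_{n\in J}\operatorname{sgn}(G'(n))e(n\theta)$. H\"older's
inequality and Lemma \ref{large}(a), applied to $\Psi^2$, give
$$
(2^{-\nu-1}|J|)^4\ \leq\ \Bigl|\sum_\alpha\hat G'(\alpha)\Psi(\alpha)\Bigr|^4
\ \leq\ x^{-0.49+o(1)}\cdot x\,\cE(J).
$$
Hence $\cE(J)/|J|^2\geq x^{0.49-o(1)}$. We apply Lemma \ref{gallagher}(b) to
$J$ and Lemma \ref{gallagher}(a) to $A_{3-i}$, obtaining
\begin{equation}\label{energy}
\sum_{p\leq x^{0.489}}\log p\left(\cE(J_p)^{-1/3}+\frac1{p-|J_p|}\right)
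\ \leq\ 2\log x+O(1).
\end{equation}

For large $p$, the expression in parentheses is at least $4.1/p$. To see this,
write $|J_p|=\lambda p$. If $|\lambda-1/2|\geq0.08$, use
$\cE(J_p)\leq(\lambda p)^3$ and $1/\lambda+1/(1-\lambda)\geq4.1$. Otherwise,
note that any nontrivial additive character has sum at most
$p/\pi+O(1)\leq p/3$ in absolute value over any subset of $\Z/p\Z$. Parseval's
identity then gives
$$
\cE(J_p)\ \leq\ \Bigl(\lambda^4+\frac{\lambda(1-\lambda)}9\Bigr)p^3
\ \leq\ \Bigl(\lambda^4+\frac1{36}\Bigr)p^3\ \leq\ 0.8(\lambda p)^3
$$
for $0.42\leq\lambda\leq0.58$. This suffices, as $0.8^{-1/3}>1.07$.

Since $4.1\cdot0.489>2$, we have contradicted (\ref{energy}). The claim
follows, and it provides $\cL=\cL_t$, $G=G_t$ and $A_i'$.

\bigskip
\noindent{\bf The second property.} As $G$ is self-adjoint, it suffices to
bound $\|Gh\|$ for $h$ supported on $\Omega$ with $\|h\|=1$. Put $X=x^4$, and
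let $h_a$ be the $L^2$ norm of $h$ on $[a/X,(a+1)/X)$. At most
$X|\Omega|+2x^3\leq2XU^{-2}$ of the $h_a$ are nonzero. Let $\alpha,\alpha'$ run,
with multiplicity, over the fractions $b/\ell$ with $\ell\in\cL$ and
$0\leq b<\ell$. Then
$$
\|Gh\|^2\ \leq\ \frac{\tau^2}{|\cL|^2}\sum h_ah_{a'},
$$
where the sum is over all $a,a',\alpha,\alpha'$ for which
$(a-a')/X-\alpha+\alpha'$ is within $1/X$ of an integer. Majorizing this
condition by a Fej\'er kernel, we get
$$
\|Gh\|^2\ \ll\ \frac{\tau^2}{|\cL|^2X}\sum_{|n|<X/4}
\Bigl|\sum_ah_ae(an/X)\Bigr|^2\Bigl(\sum_{\ell\in\cL,\ \ell\mid n}\ell\Bigr)^2.
$$
The term $n=0$ contributes $O(\tau^2)$, since $(\sum h_a)^2\leq2XU^{-2}$. For
$n\neq0$ the sum over $\ell$ is $O(U\log x)$, so by Parseval's identity these
terms contribute $O(\tau^2\log^4x)$. Thus
$\|Gh\|\ll\tau\log^2x=o(W^{-24})$, as required.

\section{Proof of Proposition \ref{operator}.}

We drop the index $i$. With $f_p$ as in Section \ref{secunc}, let $F$ be the
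average of the products $f_{p_1}\cdots f_{p_k}$ over all $k$-element subsets of
$\cP$. There are at least $(|\cP|/k)^k\geq Y/W^2$ subsets. By (\ref{fp}), $F=1$
on $A'$, its frequencies are at most $Y^2$ reduced fractions with denominators
$p_1\cdots p_k$, and
$$
\sum_\alpha|\hat F(\alpha)|^2\ \leq\ W^4/Y.
$$
Let $F_*$ be any part of the Fourier expansion of $F$. By Lemma \ref{spacing},
the translates of $S$ by the frequencies of $F$ are disjoint. Cauchy's
inequality therefore gives
\begin{equation}\label{norm}
\|Y^{1/2}1_SF_*\|\ \leq\ W^2.
\end{equation}
In particular $\|v\|\leq W^2$. Suppose that $F_*$ has $n$ frequencies, and that
$D$ is a union of at most $x^{5/2}$ arcs with $n|D|\leq U^{-2}$. If $\Omega$ is
the union of the translates of $D$ by these frequencies, then
$1_DF_*=1_DF_*1_\Omega$. So (\ref{norm}) and Proposition \ref{uncertainty} give
\begin{equation}\label{smallset}
\|Y^{1/2}1_D1_SF_*G\|\ \leq\ W^{-22}.
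\end{equation}

Write $F=F'+F''$, where $F''$ collects the coefficients of absolute value
greater than $U^2Y^{-3/2}$. Both parts are real, and $F''$ has at most
$W^4Y^2U^{-4}\leq Y^2U^{-2}$ frequencies. Put
$$
R=Y^{1/2}1_SF'G,\qquad h(\theta)=|A'|^{-1/2}\sum_{n\in A'}\frac{e(n\theta)}{G(n)}.
$$
Then $\|h\|\leq2$ and $v=Y^{1/2}1_SFGh$. Applying (\ref{smallset}) to $F''$
with $D=S$, we find that
\begin{equation}\label{Rh}
\|v-Rh\|\ \leq\ 2W^{-22}.
\end{equation}

\noindent{\bf Proof of (a).} Write $Y(F')^2=\sum_mF_m$, where $F_m$ collects
the frequencies with denominator exactly $m$. The constant term satisfies
$0\leq F_1\leq W^4$. We define the self-adjoint operator
$$
L\ =\ RR^*-F_11_SG^21_S\ =\ \sum_{m>1}1_SF_mG^21_S.
$$
Since $|S|\leq U^{-2}$, Proposition \ref{uncertainty} gives
\begin{equation}\label{LR}
\|L-RR^*\|\ \leq\ W^{-44}.
\end{equation}

Consider the pairs of frequencies $\alpha,\alpha'$ of $F$ whose sum is a given
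fraction with denominator $m$. Each prime of $m$ divides the first
denominator, the second, or both, which gives at most $9^k$ patterns. Suppose
that $n_1$ primes of $m$, and $n_0$ other primes, divide both denominators.
Then $\omega(m)+n_1+2n_0=2k$. Choosing the $n_0$ primes, and the partial
fractions of $\alpha$ at all the shared primes, determines the pair. There are
thus at most $9^kP^{2k-\omega(m)}$ pairs, and
$$
|\hat F_m|\ \leq\ Y\cdot U^4Y^{-3}\cdot9^kP^{2k-\omega(m)}\ =\ 9^kU^4P^{-\omega(m)}.
$$
Also $F_m=0$ if $\omega(m)>2k$. If $1\leq\omega(m)\leq k$, then
$1_SF_mg_\ell g_{\ell'}1_S=0$ by Lemma \ref{spacing}, because $mU^2\leq Y^2$.

For $k<\omega(m)\leq2k$ and $d=\ell\ell'$, put
$H_{m,d}=F_mg_\ell g_{\ell'}/\operatorname{Prob}(m)$, and put $H_{m,d}=0$ for
other $m$. Then $L=\E\,[1_SH_{m,d}1_S]$. We have
$\operatorname{Prob}(m)\geq P^{-\omega(m)}/e$, and the coefficients of
$g_\ell g_{\ell'}$ are at most $U$ in absolute value. This proves (a).

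\bigskip
\noindent{\bf Proof of (b).} Let $\Pi$ be the spectral projection of $L$ for
$[W^{-10},\infty)$, and put $w=\Pi Rh$. By (\ref{LR}),
$$
\|(1-\Pi)R\|^2\ =\ \|(1-\Pi)RR^*(1-\Pi)\|\ \leq\ W^{-10}+W^{-44}.
$$
With (\ref{Rh}) this gives $\|v-w\|\leq3W^{-5}$, and so $\|w\|\leq2W^2$. On
the range of $\Pi$, the operator $L$ has an inverse of norm at most $W^{10}$.
Put $u=L^{-r}w$. Then $\|u\|\leq2W^{10r+2}\leq T^{1/4}$.

Let $D$ be negligible, and put $t=10^4r$ and $D_0=D$. Let $D_{n+1}$ be the
union of the translates of $D_n$ by the frequencies of all the $H_{m,d}$, of
which there are at most $Y^5$. Then $1_{D_n}L=1_{D_n}L1_{D_{n+1}}$. Since
$Y^{5t}=T^{5\cdot10^7}$, each $D_n$ with $n\leq t$ is a union of at most
$x^{5/2}$ arcs and satisfies $Y^2|D_n|\leq U^{-2}$. So (\ref{smallset}) gives
$\|1_{D_n}R\|\leq W^{-22}$. By (\ref{LR}), it follows that
$\|1_{D_n}L1_{D_{n+1}}\|\leq W^{-40}$ for $n<t$. Hence
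$$
\|1_Du\|\ =\ \|1_DL^t(L^{-r-t}w)\|\ \leq\ W^{-40t}\cdot2W^{10(r+t)+2}\ \leq\ T^{-7},
$$
because $T=W^{40000r}$.

\section{Proof of Proposition \ref{decomposition}.}

Let $(m_1,d_1),\dots,(m_r,d_r)$ be independent copies of $(m,d)$. Then $L^r$
is the expectation of
\begin{equation}\label{word}
1_SH_{m_1,d_1}1_S\cdots H_{m_r,d_r}1_S.
\end{equation}
Call a prime of $\cP$ \emph{single} if it divides exactly one $m_n$, and
\emph{repeated} if it divides more than one. Let $\cK$ be the conditional
expectation of (\ref{word}) given the numbers $d_n$, the set of single primes,
and, for each repeated prime, the set of $n$ for which it divides $m_n$. What
remains random is the assignment of the single primes to the steps
$1,\dots,r$. They are assigned independently and uniformly.

The least common multiple $M$ of all the $m_n$ and $d_n$ is fixed by the
conditioning. If $\cK\neq0$, then $M\leq Y^{2r}U^{2r}\leq T^{3000}$. Given
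$\theta$ and $b'$, and given $m$ with $\omega(m)\leq2k$, Lemma \ref{spacing}
shows that at most one class $b$ modulo $m$ has $\theta+b/m+b'/d\in S$. So each
row and each column of $1_SH_{m,d}1_S$ has at most $U^2$ nonzero entries.
The row and column sums of $\cK$ are therefore at most $U^{8r}\leq T$, and
$\cK$ is admissible.

Let $Z$ be the number of pairs $(p,n)$ with $p$ repeated and $p\mid m_n$.
Since $P=r^4$,
$$
\E\,r^Z\ \leq\ \Bigl(1+\sum_{a\geq2}\binom ra\Bigl(\frac rP\Bigr)^a\Bigr)^{|\cP|}
\ \leq\ \Bigl(1+\frac1P\Bigr)^P\ \leq\ e.
$$
As $r^{kr/8}=T^{31.25}$, we have $Z\leq kr/8$ with probability at least
$1-T^{-30}$. We show that $\cK$ is then flat.

Fix $\theta$ and $\theta'$. The $(\theta,\theta')$ entry of (\ref{word}) is a
sum over paths $\theta=\theta_0,\theta_1,\dots,\theta_r=\theta'$ in $S$, with
$$
\theta_n-\theta_{n-1}=\frac{b_n}{m_n}+\frac{b_n'}{d_n},\qquad
(b_n,m_n)=1,\qquad k<\omega(m_n)\leq2k.
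$$
Each path has weight at most $U^{6r}$. Fix the classes $b_n'$ modulo $d_n$,
which can be done in at most $U^{2r}$ ways. Each assignment then admits at
most one path, and we bound the probability that it admits one.

A single prime $p$ occurs in only one step. So the partial fraction of that
step at $p$ must equal the partial fraction of $\theta'-\theta$ at $p$, and we
may assume that the latter is nonzero. Say that an assignment \emph{survives}
step $n$ if there are $\theta_0,\dots,\theta_n\in S$ as above with these
prescribed partial fractions. This event, and the points themselves, depend
only on which single primes are assigned to each of the first $n$ steps.

Suppose that $n\leq r/2$ and that at most $k/2$ repeated primes divide $m_n$.
Fix the primes assigned to the earlier steps, and suppose that step $n-1$ is
survived. The set $I$ of single primes assigned to step $n$ contains each
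remaining single prime independently with probability $1/(r-n+1)$. Let
$\mathcal I$ be the family of sets $I$ for which step $n$ is survived. Each
$I\in\mathcal I$ has $|I|>k/2$.

Distinct $I,I'\in\mathcal I$ give two values of $\theta_n$ in $S$. The
denominator of their difference is the product of the primes in
$I\triangle I'$ and at most $k/2$ repeated primes. By Lemma \ref{spacing} it
has more than $2k$ prime factors, so $|I\triangle I'|>k$. Consequently, if we
delete $k/2$ elements from each $I\in\mathcal I$, the resulting sets are
distinct. The deletion multiplies the probability of a set by $(r-n)^{k/2}$.
Hence
$$
\operatorname{Prob}(I\in\mathcal I)\ \leq\ (r-n)^{-k/2}\ \leq\ (2/r)^{k/2}.
$$

Since $Z\leq kr/8$, this bound applies to at least $r/4$ of the first $r/2$
steps. Therefore
$$
|\cK(\theta,\theta')|\ \leq\ U^{8r}(2/r)^{kr/8}\ \leq\ T\cdot T^{-31.25}\ \leq\ T^{-30}.
$$

\section{Proof of Proposition \ref{cancellation}.}

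Let $M\leq T^{6000}$ be the product of the moduli in the expressions
(\ref{form}) for $\cK_1$ and $\cK_2$. We need one correlation estimate, which
we prove at the end of the section.

\begin{lemma}\label{correlation}
Let $\Sigma$ be a set of at most $r^2$ nonzero elements of $M^{-1}\Z/\Z$, and
let $s_1,\dots,s_{2j-1}\in\Sigma$, not necessarily distinct. Then
$$
\Bigl|\int_\T\Gamma(\theta)\prod_{\nu=1}^{2j-1}\Gamma(\theta+s_\nu)
\prod_{s\in\Sigma}1_S(\theta+s)\,d\theta\Bigr|\ \leq\ e^{-2P}.
$$
\end{lemma}

The operator $\cK_2^*\Gamma\cK_1$ acts separately on the cosets
$\theta+M^{-1}\Z/\Z$, on each by an $M\times M$ matrix $\mathcal N_\theta$.
Let $D$ be the set of $\theta$ with $\|\mathcal N_\theta\|>T^{-1}$. It is a
union of cosets, so $\|\cK_2^*\Gamma\cK_1(1-1_D)\|\leq T^{-1}$. The matrix
changes only when a point of the coset crosses an endpoint of an arc of $S$.
So $D$ is a union of at most $2xM\leq x^2$ arcs, and it remains to bound its
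measure.

Put $\Delta_i=\cK_i\cK_i^*$. Its entries are at most $T^{-29}$, and its row
sums are at most $T^2$. We have
\begin{multline}\label{trace}
\|\mathcal N_\theta\|^{2j}\ \leq\ \operatorname{Tr}\bigl((\mathcal N_\theta^*\mathcal N_\theta)^j\bigr)\\
=\sum\Gamma(\theta_1)\Delta_2(\theta_1,\theta_2)\Gamma(\theta_2)
\Delta_1(\theta_2,\theta_3)\cdots\Gamma(\theta_{2j})\Delta_1(\theta_{2j},\theta_1),
\end{multline}
where $\theta_1,\dots,\theta_{2j}$ run over the coset of $\theta$.

First consider the terms in which no point occurs exactly once. There are $M$
choices for $\theta_1$. Of the $2j$ transitions, at most $j$ lead to a new
point, and for each of these we use the row sum. Each of the others leads to
one of at most $2j$ earlier points, and we use the bound for the entries.
These terms total at most
$$
M(4j)^{2j}T^{2j}T^{-29j}\ \leq\ T^{6001-27j}.
$$

In the remaining terms we expand each $\cK_i$ and $\cK_i^*$ by (\ref{form}) and
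integrate over $\theta$. We obtain at most $M^{4jr+1}$ integrals, with constant
coefficients of size at most $T^{4j}$. After a translation which moves a point
occurring exactly once to $\theta$, each integral is of the kind in Lemma
\ref{correlation}; a factor $1_S(\theta)$ is absorbed by $\Gamma(\theta)$. Since
$M^{4jr+1}T^{4j}\leq e^P$, they total at most $e^{-P}$.

The integral of (\ref{trace}) is thus at most $T^{6002-27j}$. By Markov's
inequality, $|D|\leq T^{6002-25j}\leq T^{-10^8}$, which proves the Proposition.

\bigskip
\noindent{\bf Proof of Lemma \ref{correlation}.}
Write $\theta=a/q+\beta$ with $(a,q)=1$, $Q/2<q\leq Q$ and
$-\delta\leq\beta<\delta$. We may assume that $\gamma(q)\neq0$, so that
$(q,M)=1$. We replace $a$ by the variable $y$ defined by $0\leq y<q$ and
$yaM\equiv1\pmod q$.

Fix $s=b/M\in\Sigma$. To $(a',q')\in\Z^2$ we attach the integers $t,t'$ given by
$$
t=q'(aM+bq)-a'qM,\qquad q'=ty-t'q.
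$$
Here $t'$ is an integer because $q'\equiv ty\pmod q$. For $q'\neq0$ we have
$a/q+s-a'/q'=t/(qq'M)$. By the Chinese Remainder Theorem,
$(a',q')\mapsto(t,t')$ is an isomorphism from $\Z^2$ onto the lattice
$$
\{(t,t')\in\Z^2:\ bq(ty-t'q)\equiv t\!\!\pmod M\},
$$
which depends only on $b$ and on the classes of $q$ and $y$ modulo $M$. Thus
$\theta+s\in S$ if and only if this lattice has a primitive vector $(t,t')$
for which $q'=ty-t'q$ has no prime factor in $\cP$ and
\begin{equation}\label{region}
Q/2<q'\leq Q,\qquad-\delta\leq\beta+\frac{t}{qq'M}<\delta.
\end{equation}
This vector is then unique, and $\Gamma(\theta+s)=\gamma(ty-t'q)$. From
(\ref{region}) we get $|t|\leq M$ and $|t'|\leq M+2$. Moreover $t\neq0$, since
otherwise $a'/q'=a/q+s$ would have denominator at least $2q>Q$.

Fix $\beta$. Split the sum over $(q,y)$ according to the classes of $q$ and $y$
modulo $M\prod_{p\in\cP}p$, and according to the vector $(t,t')$ attached to
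each $s\in\Sigma$. There are at most $e^{3P}$ cases. In each nonempty case we
have a sum
$$
\sum\gamma(q)\prod_{\nu=1}^{2j-1}\gamma(t_\nu y-t_\nu'q),\qquad0<|t_\nu|\leq M,
$$
over the coprime pairs $(q,y)$ in the given classes that lie in a region
$\mathcal R\subseteq[0,Q]^2$. By (\ref{region}), this region is defined by
$O(r^2)$ polynomial inequalities of degree at most $2$.

If $\gamma(q)\neq0$, all prime factors of $q$ exceed $e^{P^2}$. So dropping the
condition $(q,y)=1$ costs $O(Q^2e^{-P^2}\log x)$. Next, cut $[0,Q]^2$ into
squares of side $\eta Q$, where $\eta=e^{-6P}$. Each line or conic meets
$O(1/\eta)$ squares, so the squares meeting the boundary of $\mathcal R$
contribute $O(r^2\eta Q^2)$. On each square inside $\mathcal R$, Lemma
\ref{neumann} and Proposition \ref{weight} bound the sum by
$O(xe^{-P^2}\log x)$.

Finally we sum over the cases and integrate over $\beta$. Since $x=Y^2Q^2$
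and $2\delta Q^2\leq1$, the integral is
$$
\ll\ e^{3P}\bigl(r^2\eta+\eta^{-2}Y^2e^{-P^2}\log x\bigr)\ =\ o(e^{-2P}),
$$
which proves the Lemma.

\end{document}
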